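\documentclass[10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
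\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\DB}{\underline{\Omega}^0}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Pairs}{\mathbf{Pair}_k}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tHN}{\widetilde{\mathrm{HN}}}
\newcommand{\Ac}{\mathrm{Ac}}

\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{The Rouquier dimension of varieties with Du Bois singularities}
\author{Claude}
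\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a quasi-projective variety with Du Bois singularities over a field of characteristic zero. We show that the Rouquier dimension of the bounded derived category of coherent sheaves on $X$ equals $\dim X$. Thus the equality that Orlov conjectured for smooth varieties holds for all normal crossing, log canonical, and semi-log canonical varieties. We deduce this from a statement about arbitrary projective varieties of dimension $n$: for a suitable object $G$, every composite of $n+1$ $G$-coghost maps between perfect complexes is annihilated by the map from the structure sheaf to the Du Bois complex. The proof lifts Hochschild classes on a hyperresolution to the $K$-theory of twisted nilpotent endomorphisms, where one can apply truncation functors to them.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
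\tableofcontents

\section*{Introduction}

In this article we determine the dimension (in the sense of Rouquier \cite{Rouquier}) of the derived category of a variety with Du Bois singularities. Our tools are the descent properties of the Du Bois complex \cite{DuBois, GNPP} and the algebraic $K$-theory of square-zero extensions.

We fix a field $k$ of characteristic zero. A \emph{variety} is a reduced separated $k$-scheme of finite type; it need not be irreducible or equidimensional. We write $D^b(X)$ for the bounded derived category of coherent sheaves on $X$ and $\Perf(X)$ for the category of perfect complexes. All functors between derived categories are derived.

\subsection*{Rouquier dimension and singularities}
Let $G$ be an object of a triangulated category $\mathcal T$. Denote by $\langle G\rangle_1$ the class of direct summands of finite sums of shifts of $G$, and by $\langle G\rangle_{i+1}$ the class of direct summands of extensions of an object of $\langle G\rangle_i$ by an object of $\langle G\rangle_1$. The \emph{Rouquier dimension} $\Rdim\mathcal T$ is the least $n$ such that $\mathcal T=\langle G\rangle_{n+1}$ for some $G$.

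Rouquier proved in \cite[Section 7]{Rouquier} that $\Rdim D^b(X)\geq \dim X$ for every variety $X$, and that $\Rdim D^b(X)\leq 2\dim X$ if $X$ is smooth and quasi-projective. Orlov \cite{Orlov} showed that the lower bound is attained by smooth curves and conjectured that it is attained by all smooth quasi-projective varieties. The equality cannot hold for all schemes, as $\Spec k[x]/(x^2)$ shows. This leaves the problem of finding the singularities for which it does hold, which was raised for projective curves in \cite{BurbanDrozdTilting} and studied in higher dimension in \cite{BaiCote, LankOlander}.

Every variety $X$ carries a complex $\DB_X\in D^b(X)$, the zeroth graded piece of the Du Bois complex, together with a natural map $\eta\colon\calO_X\to\DB_X$. One says that $X$ has \emph{Du Bois singularities} if $\eta$ is an isomorphism.

\begin{maintheorem}[see Theorem \ref{thm:dimension}]\label{mainthm:dimension}
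Let $X$ be a quasi-projective variety over $k$ with Du Bois singularities. Then
\[
\Rdim D^b(X)=\dim X \ .
\]
\end{maintheorem}

Normal crossing singularities and seminormal curves are Du Bois, and so are rational \cite{Kovacs}, log canonical \cite{KollarKovacs}, and semi-log canonical singularities \cite[Chapter 6]{Kollar}. So Theorem \ref{mainthm:dimension} applies to all nodal curves, to the special fibers of projective semistable degenerations, and to all stable varieties. We do not assume that $X$ is normal or Cohen--Macaulay. A version for local rings is given in Corollary \ref{cor:local} below.

For smooth $X$, Theorem \ref{mainthm:dimension} is the statement of Orlov's conjecture in characteristic zero, which is not an input to our proof. Earlier results in the smooth case include del Pezzo surfaces \cite{BallardFavero} and, very recently, rational surfaces and projective bundles over curves \cite{KhromenkovPirozhkov}; the latter article also surveys the known cases. Among singular varieties, the equality was known for normal toric varieties \cite{FaveroHuang, HanlonHicksLazarev}, for cycles of projective lines \cite{BurbanDrozdGentle, HanlonHicks}, and for some examples coming from mirror symmetry \cite{BaiCote}. For general nodal projective curves the upper bound $2$ was proved in \cite{BurbanDrozdGavran, LankOlander}, and the bound $2\dim X$ is extended to certain mildly singular varieties in \cite{LankPeng}.

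The closest earlier work is that of Lank and Olander \cite{LankOlander}. They show that $\Rdim D^b(X)\leq\Rdim D^b(\widetilde X)$ whenever $\pi\colon \widetilde X\to X$ is proper and $\calO_X\to\pi_*\calO_{\widetilde X}$ splits. Granting Orlov's conjecture, this gives Theorem \ref{mainthm:dimension} for rational singularities. One cannot go further with a single resolution, since by \cite{Kovacs} such a splitting characterizes rational singularities. On a Du Bois variety, the structure sheaf is glued from a whole diagram of smooth varieties, and generating the pieces one at a time adds up their Rouquier dimensions. The point of Theorem \ref{mainthm:dimension} is that this gluing costs nothing.

\subsection*{Coghost maps and the Du Bois complex}
A morphism $F\to F'$ is called \emph{$G$-coghost} if the induced map $\Hom(F',G[j])\to\Hom(F,G[j])$ is zero for all $j\in\Z$. Upper bounds for the Rouquier dimension amount to the vanishing of composites of coghost maps (see \cite{OppermannStovicek}). We obtain Theorem \ref{mainthm:dimension} from the following result, in which the singularities are arbitrary.

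\begin{maintheorem}[see Theorem \ref{thm:coghosts}]\label{mainthm:coghosts}
Let $X$ be a projective variety of dimension $n$ over $k$. There is an object $G\in D^b(X)$ such that, for every chain $F_0\to F_1\to\cdots\to F_{n+1}$ of $G$-coghost maps between perfect complexes, the composite
\[
F_0\longrightarrow F_{n+1}\xrightarrow{\ 1\otimes\eta\ } F_{n+1}\otimes\DB_X
\]
is zero.
\end{maintheorem}

On a regular variety, Olander \cite{Olander} proved a statement of this kind with $G$ replaced by the infinite family of all powers of an ample line bundle. He uses that a map which vanishes on cohomology sheaves lowers the canonical filtration by one step. We use the same mechanism, but for complexes of vector spaces. The difficulty is to make do with a single test object, independent of the $F_i$.

\subsection*{Traces and nilpotent $K$-theory}
By Grothendieck duality, Theorem \ref{mainthm:coghosts} says that certain traces vanish. The underlying statement about traces holds in every cohomological degree, and it makes no reference to the dimension of the variety.

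\begin{maintheorem}[see Theorem \ref{thm:traces}]\label{mainthm:traces}
Let $Y$ be a projective variety over $k$, let $\calE$ be a bounded complex of vector bundles on $Y$ in non-negative degrees, and let $m\geq 0$. There is an object $G\in D^b(Y)$ with the following property. If a morphism $u\colon F\to F\otimes\calE[m]$ factors in $\Perf(Y)$ as
\[
F=F_0\longrightarrow F_1\longrightarrow\cdots\longrightarrow F_{m+1}\longrightarrow F\otimes\calE[m]
\]
and the first $m+1$ maps are $G$-coghost, then $\tr(u)\in H^m(Y,\calE)$ maps to zero in $H^m(Y,\calE\otimes\DB_Y)$.
\end{maintheorem}

The image of $\tr(u)$ is detected by pairing with finitely many Hochschild classes on a hyperresolution of $Y$. Using Goodwillie's theorem \cite{Goodwillie}, we lift these to the $K$-theory of a category of twisted nilpotent endomorphisms (Sections \ref{section:Hochschild} and \ref{section:traces}). This step follows the relation between $K$-theory and Hochschild homology with coefficients found by Dundas and McCarthy \cite{DundasMcCarthy}. In Section \ref{section:nil} we show that such $K$-theory classes can be pushed forward along functors that are additive but not exact, such as the truncations $\tau^{\leq j}$. Shifting shows that the result is independent of $j$, and letting $j$ tend to $\pm\infty$ gives the vanishing. The main inputs here are the stable envelope of an additive category \cite{Klemenc, RamziSosniloWinges} and the d\'evissage theorem of Burklund and Levy \cite{BurklundLevy}. The object $G$ records the finitely many objects that occur in a relation in $K$-theory, so it is not explicit.

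Duality on a singular variety $X$ produces traces with coefficients in a complex that is in general not perfect. In Section \ref{section:DuBois} we replace it by a complex as in Theorem \ref{mainthm:traces}, at the price of passing to a variety $Y\to X$ of larger dimension.

\section{The Du Bois complex and Grassmannians}\label{section:DuBois}

In this section we recall the properties of $\DB_X$ that we need. We then show that its top cohomology with coefficients in a coherent complex is detected by a complex of vector bundles in non-negative degrees.

\subsection{The Du Bois complex}
The complex $\DB_X$ may be defined as the derived pushforward to the Zariski site of the cdh-sheafification of $\calO$. We refer to \cite{DuBois, GNPP, HuberJoerder} for the following facts.
\begin{enumerate}[(DB1)]
\item The map $\eta\colon\calO_X\to\DB_X$ is functorial in $X$ and compatible with restriction to open subsets. It is an isomorphism if $X$ is smooth or a simple normal crossing divisor in a smooth variety.
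\item If $X$ is projective, there is a diagram of smooth projective varieties $\epsilon_\alpha\colon X_\alpha\to X$, indexed by a finite poset, such that $\DB_X\simeq\lim_\alpha\epsilon_{\alpha*}\calO_{X_\alpha}$. We call such a diagram a \emph{hyperresolution}.
\item Let $p\colon X'\to X$ be a proper morphism of varieties that is an isomorphism over the complement of a closed subvariety $Z$, and let $Z'$ be the reduced preimage of $Z$. Then the natural map $\fib(\DB_X\to\DB_Z)\to p_*\fib(\DB_{X'}\to\DB_{Z'})$ is an isomorphism.
\end{enumerate}

\begin{nota}
Let $Z\to X$ be a morphism of projective varieties and let $\calM\in D^-_{\mathrm{coh}}(X)$. We write $\calM_Z$ for the pullback of $\calM$ and put
\[
\bH(Z,\calM)=R\Gamma\big(Z,\calM_Z\otimes\DB_Z\big) \ .
\]
\end{nota}

\begin{lemma}\label{lem:compact supports}
Let $Z'\subseteq Z$ be a closed subvariety and let $\overline U\to Z$ be a morphism from a smooth projective variety that is an isomorphism over $U=Z\setminus Z'$. Assume that the reduced preimage $D$ of $Z'$ is a (possibly empty) simple normal crossing divisor. Then there is a natural isomorphism
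\[
\fib\big(\bH(Z,\calM)\to\bH(Z',\calM)\big)\simeq R\Gamma\big(\overline U,\calM_{\overline U}(-D)\big) \ .
\]
\end{lemma}

\begin{proof}
By (DB1) we have $\fib(\DB_{\overline U}\to\DB_D)\simeq\calO_{\overline U}(-D)$. Now apply (DB3) and the projection formula.
\end{proof}

\subsection{Passing to vector bundles in non-negative degrees}
The next construction uses the Grassmannians that appear in Kempf's desingularization of varieties of complexes \cite{Kempf}.

\begin{proposition}\label{prop:Grassmannian}
Let $X$ be a projective variety of dimension $n$ and let $\calM\in D^b(X)$. Assume that $\calM$ has no cohomology in negative degrees at the generic points of the $n$-dimensional components of $X$. Then there are a morphism $\pi\colon Y\to X$ of projective varieties, a bounded complex $\calE$ of vector bundles on $Y$ in non-negative degrees, and a morphism $\gamma\colon\pi^*\calM\to\calE$ such that the induced map
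\[
H^n\big(X,\calM\otimes\DB_X\big)\longrightarrow H^n\big(Y,\calE\otimes\DB_Y\big)
\]
is injective.
\end{proposition}

\begin{proof}
Represent $\calM$ by a bounded above complex $(\calV,d)$ of vector bundles, each of constant rank, and let $s=\rk\calV^0$. It suffices to prove the claim for $\calM\oplus\calO_X^{s+1}$, so we add the summand $\calO_X^{s+1}$ to $\calV^0$, with zero differentials. At every point $x\in X$ we then have
\begin{equation}\label{eq:ranks}
\rk d^{-1}(x)\leq s<\dim\ker d^0(x) \ .
\end{equation}
In the Grassmannian of rank $s$ subbundles $S$ of $\calV^0$, let $Y$ be the closed subvariety on which $d^{-1}$ lands in $S$ and $d^0$ vanishes on $S$. Let $\pi\colon Y\to X$ be the projection and define
\[
\calE=\big[\calV^0_Y/S\longrightarrow\calV^1_Y\longrightarrow\calV^2_Y\longrightarrow\cdots\big] \ ,
\]
with $\gamma\colon\calV_Y\to\calE$ the quotient map.

For a closed subvariety $Z\subseteq X$, denote by $C(Z)$ the cone of $\bH(Z,\calV)\to\bH(\pi^{-1}Z,\calE)$, where the preimage is given its reduced structure. We prove by Noetherian induction that
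\begin{equation}\label{eq:cone}
H^i\big(C(Z)\big)=0\qquad\text{for all } i\geq n-1 \ .
\end{equation}
The case $Z=X$ and $i=n-1$ is the assertion.

Suppose that $Z\neq\emptyset$. Choose a non-empty smooth irreducible open subset $U\subseteq Z$ on which $d^{-1}$ and $d^0$ have constant rank, and put $Z'=Z\setminus U$. The image of $d^{-1}|_U$ and the kernel of $d^0|_U$ are subbundles of $\calV^0_U$, and they define a section over $U$ of a product of two Grassmann bundles over $Z$. Resolving the closure of this section, we find $\overline U\to Z$ and $D$ as in Lemma \ref{lem:compact supports}, with $U$ dense in $\overline U$, such that the two subbundles extend to subbundles $I\subseteq J\subseteq\calV^0_{\overline U}$. By density, $d^{-1}$ lands in $I$ and $d^0$ vanishes on $J$.

Let $p\colon\Gamma\to\overline U$ be the Grassmann bundle of rank $s$ subbundles $S$ with $I\subseteq S\subseteq J$. The natural map $\Gamma\to\pi^{-1}Z$ is an isomorphism over $\pi^{-1}U$, and $p^{-1}D$ is a simple normal crossing divisor. By \eqref{eq:ranks}, the fibers of $p$ are non-empty and the tautological subbundle $S/p^*I$ has smaller rank than $J/I$. Hence $p_*\calO_\Gamma=\calO_{\overline U}$ and $p_*(S/p^*I)=0$. It follows that
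\[
p_*\calE_\Gamma\simeq\big[\calV^0_{\overline U}/I\longrightarrow\calV^1_{\overline U}\longrightarrow\cdots\big] \ ,
\]
so the cone of $\calV_{\overline U}\to p_*\calE_\Gamma$ is the complex
\[
Q=\big[\cdots\longrightarrow\calV^{-2}_{\overline U}\longrightarrow\calV^{-1}_{\overline U}\longrightarrow I\big] \ ,
\]
with $I$ in degree $-1$. Applying Lemma \ref{lem:compact supports} to $\overline U\to Z$ and to $\Gamma\to\pi^{-1}Z$, we obtain an exact triangle
\[
R\Gamma\big(\overline U,Q(-D)\big)\longrightarrow C(Z)\longrightarrow C(Z') \ .
\]
The cohomology sheaves of $Q$ have support of dimension at most $n-1$. This is clear if $\dim U<n$. If $\dim U=n$, then the function field of $U$ is the local ring of $X$ at the generic point of an $n$-dimensional component, and $Q$ is generically exact by our assumption on $\calM$. Since $Q$ lives in degrees $\leq -1$, we conclude that $H^i(\overline U,Q(-D))=0$ for $i\geq n-1$. Thus \eqref{eq:cone} for $Z'$ implies \eqref{eq:cone} for $Z$.
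\end{proof}

\section{Nilpotent $K$-theory and truncations}\label{section:nil}

In this section we prove the categorical vanishing theorem behind our results. From now on we work with $\infty$-categories. A \emph{stable category} is a small idempotent complete stable $\infty$-category, and $\map$ denotes its mapping spectra. We write $K$ for non-connective algebraic $K$-theory. It commutes with filtered colimits and takes Verdier sequences, up to idempotent completion, to fiber sequences. The suspension functor acts on $K$-groups as $-1$.

\subsection{Twisted nilpotent endomorphisms}
A \emph{pair} $(\calC,T)$ is a stable category $\calC$ with an exact endofunctor $T$. A \emph{morphism of pairs} $(\calC,T)\to(\calC',T')$ is an exact functor $V\colon\calC\to\calC'$ with a natural transformation $\theta\colon VT\to T'V$.

The objects $P\in\calC$ equipped with a map $\varphi\colon P\to TP$ form a stable category, the lax equalizer of $\id$ and $T$ (see \cite{HarpazNikolausSaunier} for a systematic treatment). The functor $\iota\colon P\mapsto(P,0)$ is exact, and we have
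\begin{equation}\label{eq:maps in Nil}
\map(\iota P,\iota Q)\simeq\map(P,Q)\oplus\map(P,TQ)[-1] \ .
\end{equation}

\begin{definition}
We denote by $\Nil(\calC,T)$ the thick subcategory generated by the objects $\iota P$. Forgetting $\varphi$ is a retraction of $\iota$, so that there is a splitting
\[
K\big(\Nil(\calC,T)\big)\simeq K(\calC)\oplus\tK(\calC,T) \ .
\]
This defines the spectrum $\tK(\calC,T)$.
\end{definition}

A morphism of pairs $(V,\theta)$ induces the exact functor $(P,\varphi)\mapsto(VP,\theta\circ V\varphi)$. This makes $\Nil$ and $\tK$ functorial.

\begin{example}\label{ex:square-zero}
Let $Y$ be a variety and $N\in\Perf(Y)$. Then $\Nil(\Perf(Y),N[1]\otimes-)$ is the category of perfect modules over the trivial square-zero extension $\calO_Y\oplus N$, and $\iota$ is extension of scalars (see \cite[Section 3]{Raskin}).
\end{example}

We will use the following combination of Barwick's theorem of the heart and Quillen's d\'evissage.

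\begin{theorem}[{\cite[Theorem 1.3]{BurklundLevy}}]\label{thm:devissage}
Let $\calC\to\calD$ be an exact functor of stable categories whose image generates $\calD$. If $\calC$ has a bounded $t$-structure on whose heart the functor is fully faithful, then $K_i(\calC)\to K_i(\calD)$ is an isomorphism for all $i\geq 0$.
\end{theorem}

It implies a categorical form of Waldhausen's vanishing theorem for Nil groups \cite{Waldhausen}.

\begin{corollary}\label{cor:Nil vanishes}
If $\calC$ has a bounded $t$-structure whose heart is preserved by $T$, then $\tK_i(\calC,T)=0$ for all $i\geq 0$.
\end{corollary}

\begin{proof}
For $P$ and $Q$ in the heart, the second summand in \eqref{eq:maps in Nil} has no homotopy groups in non-negative degrees. So Theorem \ref{thm:devissage} applies to $\iota$.
\end{proof}

\subsection{The stable envelope}
Let $(\calC,T)$ be a pair. For a full additive subcategory $\calA\subseteq\calC$, consider the category of additive functors from $\calA^{\mathrm{op}}$ to spectra. Let $\calS(\calA)$ be its thick subcategory generated by the objects
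\[
\nu P=\tau_{\geq 0}\map(-,P)\qquad\text{for } P\in\calA \ .
\]
This is the \emph{stable envelope} of $\calA$: for every stable category $\calD$, restriction along $\nu$ identifies exact functors $\calS(\calA)\to\calD$ with additive functors $\calA\to\calD$. We have $\map(\nu P,\nu Q)=\tau_{\geq 0}\map(P,Q)$, so $\calS(\calA)$ is a full subcategory of $\calS=\calS(\calC)$. The identity of $\calC$ extends to an exact functor $q\colon\calS\to\calC$, and $\nu T$ extends to an exact endofunctor $\widetilde T$ of $\calS$. In this way $q$ becomes a morphism of pairs $(\calS,\widetilde T)\to(\calC,T)$.

We recall the acyclic objects of $\calS$ (see \cite{Klemenc} and \cite[Section 5]{RamziSosniloWinges}). Given a cofiber sequence $P'\to P\to P''$ in $\calC$, write $[P',P,P'']\in\calS$ for the total cofiber of $\nu P'\to\nu P\to\nu P''$. By the long exact sequence of homotopy groups, this is the presheaf of abelian groups
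\[
\operatorname{coker}\big(\Hom(-,P)\longrightarrow\Hom(-,P'')\big) \ ,
\]
placed in degree zero. So these objects are precisely the finitely presented additive presheaves on the homotopy category of $\calC$. As this category has weak kernels, finitely presented presheaves are closed under kernels, cokernels, and extensions. Let $\Ac$ be the category of additive presheaves of spectra that have finitely many non-zero homotopy presheaves, all finitely presented. It is a thick subcategory of $\calS$, it is annihilated by $q$, and it has a bounded $t$-structure whose heart consists of the objects $[P',P,P'']$. Since $T$ is exact, we have $\widetilde T[P',P,P'']=[TP',TP,TP'']$. Thus $\widetilde T$ preserves $\Ac$ and its heart.

\begin{proposition}\label{prop:additive}
The map $q_*\colon\tK_i(\calS,\widetilde T)\to\tK_i(\calC,T)$ is an isomorphism for all $i\geq 1$.
\end{proposition}

\begin{proof}
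We claim that
\begin{equation}\label{eq:Verdier}
\Nil(\Ac,\widetilde T)\longrightarrow\Nil(\calS,\widetilde T)\xrightarrow{\ q\ }\Nil(\calC,T)
\end{equation}
is a Verdier sequence up to idempotent completion. For $Q\in\calC$ and $l\geq 0$ put
\[
\nu_lQ=\Sigma^{-l}\nu(\Sigma^lQ)=\tau_{\geq -l}\map(-,Q) \ .
\]
The cofiber of $\nu_lQ\to\nu_{l+1}Q$ is a shift of $[\Sigma^lQ,0,\Sigma^{l+1}Q]$, so it lies in $\Ac$. Moreover, $\widetilde T$ takes the system $(\nu_lQ)_l$ to the system $(\nu_lTQ)_l$. For $R\in\Nil(\calS,\widetilde T)$ consider the map
\[
\colim_l\,\map(R,\iota\nu_lQ)\longrightarrow\map(qR,\iota Q) \ .
\]
By \eqref{eq:maps in Nil} it is an equivalence for $R=\iota\nu P$, and hence it is one for all $R$. In particular, the ind-object $(\iota\nu_lQ)_l$ is right orthogonal to $\Nil(\Ac,\widetilde T)$. It differs from $\iota\nu Q$ by an ind-object of $\Nil(\Ac,\widetilde T)$, so the left hand side is the mapping spectrum from $R$ to $\iota\nu Q$ in the Verdier quotient. Since the objects $\iota\nu Q$ generate $\Nil(\calS,\widetilde T)$ and their images generate $\Nil(\calC,T)$, the claim follows.

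The same argument with $T=0$ applies to the sequence $\Ac\to\calS\to\calC$, which is a retract of \eqref{eq:Verdier}. We obtain a fiber sequence
\[
\tK(\Ac,\widetilde T)\longrightarrow\tK(\calS,\widetilde T)\longrightarrow\tK(\calC,T) \ ,
\]
whose first term has no homotopy groups in non-negative degrees by Corollary \ref{cor:Nil vanishes}.
\end{proof}

\subsection{A vanishing theorem}

\begin{definition}\label{def:negligible}
Let $(\calC,T)$ be a pair, let $Z\in\calC$, and let $r\geq 1$. A morphism of pairs
\[
(V,\theta)\colon(\calC,T)\longrightarrow\big(\Perf(k),[r]\big)
\]
is \emph{$Z$-negligible} if $\theta$ is a composite
\[
VT=W_0\longrightarrow W_1\longrightarrow\cdots\longrightarrow W_r=V[r]
\]
of $r$ natural transformations between exact functors $\calC\to\Perf(k)$ such that all maps $H^*(W_aZ)\to H^*(W_{a+1}Z)$ are zero.
\end{definition}

\begin{theorem}\label{thm:vanishing}
Let $(\calC,T)$ be a pair and let $\zeta\in\tK_i(\calC,T)$ with $i\geq 1$. There is an object $Z\in\calC$ such that every $Z$-negligible morphism $(\calC,T)\to(\Perf(k),[r])$ sends $\zeta$ to zero.
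\end{theorem}

\begin{proof}
We first choose $Z$. The suspension of $\calC$ is an additive autoequivalence that commutes with $T$. It therefore induces an autoequivalence $\sigma$ of the pair $(\calS,\widetilde T)$, and hence of $\Nil(\calS,\widetilde T)$, with $\sigma(\nu P)=\nu(\Sigma P)$. This is not the suspension of $\calS$, but we do have $q\sigma\simeq\Sigma q$. By Proposition \ref{prop:additive}, the class $\zeta$ has a unique lift $\widetilde\zeta\in\tK_i(\calS,\widetilde T)$, and uniqueness forces $\sigma_*\widetilde\zeta=-\widetilde\zeta$.

For $Z\in\calC$ put $\calA_Z=\langle Z\rangle_1$, and let $\calN_Z\subseteq\Nil(\calS,\widetilde T)$ be the thick subcategory generated by the $\iota\nu P$ with $P\in\calA_Z$. These subcategories are preserved by $\sigma$ and form a filtered system with union $\Nil(\calS,\widetilde T)$. Hence we can fix $Z$ and a class $\xi\in K_i(\calN_Z)$ that maps to $\widetilde\zeta$ and satisfies
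\begin{equation}\label{eq:shift relation}
\sigma_*\xi=-\xi\qquad\text{in } K_i(\calN_Z) \ .
\end{equation}

Now let $(V,\theta)$ be $Z$-negligible, and let $\Phi\colon\Nil(\calC,T)\to\Nil(\Perf(k),[r])$ be the induced functor. We construct truncations of $\Phi q$ on $\calN_Z$. Equip $\Fun(\calA_Z,\Perf(k))$ with the pointwise $t$-structure. For $j\in\Z$, the space of maps $\tau^{\leq j}W_a\to H^j(W_{a+1})[-j]$ in this category is the discrete set of natural transformations $H^j(W_a)\to H^j(W_{a+1})$. The given map $W_a\to W_{a+1}$ is zero on cohomology at $Z$, and thus on all of $\calA_Z$. So $\tau^{\leq j}W_a\to\tau^{\leq j}W_{a+1}$ lifts to a map
\[
\tau^{\leq j}W_a\longrightarrow\tau^{\leq j-1}W_{a+1} \ ,
\]
and the space of such lifts is contractible. Write $V_j=\tau^{\leq j}V$, an additive functor on $\calC$. Composing $r$ of these lifts, we obtain a transformation of functors on $\calA_Z$
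\[
\theta_j\colon V_jT=\tau^{\leq j}W_0\longrightarrow\tau^{\leq j-r}W_r=V_j[r] \ .
\]
Let $\widetilde V_j\colon\calS\to\Perf(k)$ be the exact extension of $V_j$. Then $\theta_j$ extends to a transformation $\widetilde V_j\widetilde T\to\widetilde V_j[r]$ of functors on $\calS(\calA_Z)$. The underlying object of every $(R,\varphi)\in\calN_Z$ lies in $\calS(\calA_Z)$. We may therefore define an exact functor
\[
\Phi_j\colon\calN_Z\longrightarrow\Nil\big(\Perf(k),[r]\big),\qquad (R,\varphi)\longmapsto\big(\widetilde V_jR,\ \theta_j\circ\widetilde V_j\varphi\big) \ .
\]
It does land in $\Nil$, because it sends $\iota\nu P$ to $\iota V_jP$. By construction, the map $V_j\to V$ induces a natural transformation $\Phi_j\to\Phi q$.

Exact functors, and transformations between them, commute canonically with $\Sigma$, and we have $\tau^{\leq j}\Sigma=\Sigma\tau^{\leq j+1}$. By the uniqueness of the above lifts, this gives an equivalence $\Phi_j\sigma\simeq\Sigma\Phi_{j+1}$. Together with \eqref{eq:shift relation} we find
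\[
-(\Phi_j)_*\xi=(\Phi_j)_*\sigma_*\xi=-(\Phi_{j+1})_*\xi \ .
\]
Thus the class $(\Phi_j)_*\xi$ does not depend on $j$.

Finally, $\xi$ comes from the thick subcategory $\calN'\subseteq\calN_Z$ generated by finitely many of the objects $\iota\nu(\Sigma^bZ)$. The corresponding complexes $V(\Sigma^bZ)$ are bounded. For $j\ll0$, the functor $\Phi_j$ therefore vanishes on $\calN'$, so that $(\Phi_j)_*\xi=0$. For $j\gg0$, the transformation $\Phi_j\to\Phi q$ is an equivalence on $\calN'$, so that $(\Phi_j)_*\xi=\Phi_*\zeta$. We conclude that $\Phi_*\zeta=0$.
\end{proof}

\section{From Hochschild homology to $K$-theory}\label{section:Hochschild}

In this section we explain how to lift Hochschild classes on smooth varieties to classes to which Theorem \ref{thm:vanishing} applies. We need a construction that is natural for pushforwards, so that it passes to the colimit over a hyperresolution.

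\subsection{Hochschild homology of pairs}
Let $\Pairs$ be the $\infty$-category of $k$-linear pairs and $k$-linear morphisms. It is symmetric monoidal under $\otimes_k$, with unit $\unit=(\Perf(k),\id)$. We abbreviate $\unit(r)=(\Perf(k),[r])$, so that $\unit(r)$ and $\unit(-r)$ are inverse to each other.

For $A=(\calC,T)\in\Pairs$ and a subfield $k_0\subseteq k$, let $\HH(A/k_0)$ be the Hochschild homology of $\calC$ over $k_0$ with coefficients in the bimodule $\map(-,T-)$. In other words, this is the categorical trace of $T$. By \cite[Section 2]{HoyoisScherotzkeSibilla} it is functorial in $A$, and $\HH(-/k)\colon\Pairs\to D(k)$ is symmetric monoidal. We also use the natural equivalences
\begin{equation}\label{eq:base change}
\HH(A/k_0)\simeq\HH(A/\Q)\otimes_{\HH(k_0/\Q)}k_0\qquad\text{and}\qquad\HH(A/k)\simeq\colim_{k_0}\,\HH(A/k_0) \ ,
\end{equation}
where the colimit runs over the finitely generated subfields of $k$. Both can be read off from the cyclic bar construction. Note that $\pi_r\HH(\unit(r)/k_0)=k$ for every $k_0$.

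\begin{nota}
For a variety $Y$ and $\calL\in\Perf(Y)$ we write $A(Y,\calL)=(\Perf(Y),\calL\otimes-)\in\Pairs$.
\end{nota}

Pullback along $\phi\colon Y'\to Y$ defines a morphism $\phi^*\colon A(Y,\calL)\to A(Y',\phi^*\calL)$. A morphism $\unit(-r)\to A(Y,\calL)$ is the same as a perfect complex $F$ with a map $u\colon F\to F\otimes\calL[r]$. We denote this morphism by $x_u$, and the image of $1\in k$ under it by $\ch(u)\in\pi_{-r}\HH(A(Y,\calL)/k)$.

\begin{lemma}\label{lem:rank part}
There is a map $\HH(A(Y,\calL)/k)\to R\Gamma(Y,\calL)$, natural for pullbacks, that sends $\ch(u)$ to $\pm\tr(u)\in H^r(Y,\calL)$.
\end{lemma}

\begin{proof}
Traces commute with extension of scalars from $\Perf(k)$ to $\Perf(Y)$. So the $\Perf(Y)$-linear pair $A(Y,\calL)\otimes_k\Perf(Y)$ has trace $\HH(A(Y,\calL)/k)\otimes_k\calO_Y$. Restriction to the diagonal is a $\Perf(Y)$-linear morphism from this pair to $A(Y,\calL)$, whose $\Perf(Y)$-linear trace is $\calL$. This gives a map $\HH(A(Y,\calL)/k)\otimes_k\calO_Y\to\calL$, compatible with pullbacks, and we take its adjoint. The composite of $x_u\otimes_k\Perf(Y)$ with restriction to the diagonal is the $\Perf(Y)$-linear morphism $(F\otimes-,u)$. The map that it induces on traces is $\calO_Y\to F\otimes F^\vee\to F\otimes\calL[r]\otimes F^\vee\to\calL[r]$, up to shift, and this is $\tr(u)$.
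\end{proof}

Call a morphism of pairs $(V,\theta)$ \emph{strict} if $\theta$ is invertible.

\begin{lemma}\label{lem:duals}
If $Y$ is smooth and projective, then $A(Y,\calL)$ is dualizable in $\Pairs$, with dual $A(Y,\calL^\vee)$. If $\phi\colon Y'\to Y$ is a morphism of smooth projective varieties, then the dual of $\phi^*$ is strict.
\end{lemma}

\begin{proof}
We have $A(Y,\calL)\otimes A(Y,\calL^\vee)=A(Y\times Y,\calL\boxtimes\calL^\vee)$. The category $\Perf(Y)$ is self-dual, with evaluation $R\Gamma(Y,\Delta^*-)$ and coevaluation $\Delta_*\calO_Y$. The maps $\calL\otimes\calL^\vee\to\calO_Y$ and $\calO_Y\to\calL\otimes\calL^\vee$ promote these functors to morphisms of pairs. The triangle identities follow from those for $\Perf(Y)$ and for $\calL$. The dual of $\phi^*$ has underlying functor $\phi_*$. Its structure map is the composite
\[
\phi_*(P\otimes\phi^*\calL^\vee)\longrightarrow\phi_*(P\otimes\phi^*\calL^\vee\otimes\phi^*\calL)\otimes\calL^\vee\longrightarrow\phi_*P\otimes\calL^\vee
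\]
of a coevaluation and an evaluation, which is the isomorphism in the projection formula.
\end{proof}

\subsection{Lifting classes}
Let $\HN$ denote negative cyclic homology over $\Q$. For $A\in\Pairs$ we define the summand $\tHN(A)$ of $\HN(\Nil(A))$ in the same way as $\tK(A)$. The Goodwillie--Jones Chern character gives a natural map $\tK(A)_\Q\to\tHN(A)$.

\begin{proposition}\label{prop:Goodwillie}
Let $Y$ be a variety and let $N$ be a bounded complex of vector bundles on $Y$ in non-positive degrees. For $A=A(Y,N[1])$ the map $\tK(A)_\Q\to\tHN(A)$ is an equivalence.
\end{proposition}

\begin{proof}
By Example \ref{ex:square-zero}, the two sides are the relative theories of the extension $\calO_Y\oplus N\to\calO_Y$. Since $K_\Q$ and $\HN$ are localizing invariants, both sides satisfy Mayer--Vietoris for open covers of $Y$. So we may assume that $Y$ is affine. Then $\calO_Y\oplus N\to\calO_Y$ is a map of connective $\Q$-algebras that is surjective on $\pi_0$ with nilpotent kernel. For such maps, relative rational $K$-theory and relative negative cyclic homology agree by Goodwillie's theorem \cite{Goodwillie} (see also \cite[Section 3]{LandTamme}).
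\end{proof}

Goodwillie's theorem concerns homology over $\Q$, whereas Lemma \ref{lem:duals} is a duality over $k$. Classes over $k$ need not lift to classes over $\Q$. We get around this by multiplying with a differential form of top degree.

\begin{lemma}\label{lem:lambda}
Let $k_0\subseteq k$ be a finitely generated subfield of transcendence degree $e$ over $\Q$. There is a map
\[
\lambda\colon\HH(A/k_0)[e]\longrightarrow\tHN(A) \ ,
\]
natural in $A\in\Pairs$, that is injective on $\pi_r\HH(\unit(r)/k_0)=k$ for every $r\geq 1$.
\end{lemma}

\begin{proof}
We have $\pi_*\HH(k_0/\Q)=\Omega^*_{k_0/\Q}$. A generator $\omega$ of $\Omega^e_{k_0/\Q}$ thus identifies the $\HH(k_0/\Q)$-module $\tau_{\geq e}\HH(k_0/\Q)$ with $k_0[e]$. By \eqref{eq:base change}, the resulting module map $k_0[e]\to\HH(k_0/\Q)$ induces a natural map $\HH(A/k_0)[e]\to\HH(A/\Q)$.

Write $A=(\calC,T)$. The identity of $TP$, viewed in the second summand of \eqref{eq:maps in Nil}, defines a natural map $\iota(TP[-1])\to\iota P$. So $\iota$ is a morphism of pairs $(\calC,T[-1])\to(\Nil(A),\id)$, naturally in $A$. It induces a map $\HH(A/\Q)\to\HH(\Nil(A)/\Q)[1]$. We let $\lambda$ be the composite
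\[
\HH(A/k_0)[e]\longrightarrow\HH(A/\Q)\longrightarrow\HH\big(\Nil(A)/\Q\big)[1]\longrightarrow\HN\big(\Nil(A)\big)\longrightarrow\tHN(A) \ .
\]
Here the third map is the transfer for the circle action, whose composite with $\HN\to\HH$ is Connes' operator $B$, and the last map is the projection.

For $A=\unit(r)$ we have $\Nil(A)=\Perf(k\oplus k\varepsilon)$, where $\varepsilon$ has homological degree $r-1$ and $\varepsilon^2=0$. The K\"unneth formula gives
\[
\HH_*(k\oplus k\varepsilon/\Q)=\Omega^*_{k/\Q}\otimes_\Q\HH_*(\Q\oplus\Q\varepsilon/\Q) \ .
\]
For $a\in k$, the image of $\lambda(a)$ in this group is $B(a\omega\otimes\varepsilon)=d(a\omega)\otimes\varepsilon\pm a\omega\otimes B\varepsilon$. The classes $\varepsilon$ and $B\varepsilon$ form a basis of the part of $\HH_*(\Q\oplus\Q\varepsilon/\Q)$ that is linear in $\varepsilon$. Moreover, $\omega$ is non-zero in $\Omega^e_{k/\Q}$, because we are in characteristic zero. Hence $\lambda(a)\neq0$ for $a\neq0$.
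\end{proof}

\section{Traces of coghost maps}\label{section:traces}

Throughout this section we fix a projective variety $Y$, a bounded complex $\calE$ of vector bundles on $Y$ in non-negative degrees, and an integer $m\geq0$. We put $r=m+1$ and choose a hyperresolution $(Y_\alpha)$ of $Y$.

\subsection{The dual pair of a hyperresolution}
Write
\[
A=A(Y,\calE[-1])\qquad\text{and}\qquad A_\alpha=A(Y_\alpha,\calE_{Y_\alpha}[-1]) \ .
\]
Under pullback, the $A_\alpha$ form a finite diagram in $\Pairs$ with compatible morphisms $A\to A_\alpha$. By Lemma \ref{lem:duals}, the duals $A_\alpha^\vee=A(Y_\alpha,\calE^\vee_{Y_\alpha}[1])$ form a diagram with strict transition morphisms. We let $\calC$ be the colimit of the underlying $k$-linear stable categories and $T$ the induced endofunctor, and we put $A^*=(\calC,T)$.

The pair $A^*$ is the colimit of the $A_\alpha^\vee$ in $\Pairs$. Indeed, the space of morphisms $(\calC,T)\to(\calD,T')$ is the core of the lax equalizer of the endofunctors $V\mapsto VT$ and $V\mapsto T'V$ of $\Fun_k(\calC,\calD)$, and lax equalizers commute with limits. Since $\otimes_k$ preserves colimits of stable categories in each variable, we similarly have $A^*\otimes A=\colim_\alpha A_\alpha^\vee\otimes A$.

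The morphisms $A\to A_\alpha$ correspond to compatible morphisms $A^\vee_\alpha\otimes A\to\unit$, and hence to a morphism
\[
\beta\colon A^*\otimes A\longrightarrow\unit \ .
\]
Explicitly, this is a functor $\beta\colon\calC\times\Perf(Y)\to\Perf(k)$, exact and $k$-linear in each variable, together with a natural transformation
\begin{equation}\label{eq:beta}
\beta(TP,F\otimes\calE[-1])\longrightarrow\beta(P,F) \ .
\end{equation}

\begin{definition}
Let $u\colon F\to F\otimes\calE[m]$ be a morphism in $\Perf(Y)$, and let $x_u\colon\unit(-r)\to A$ be the associated morphism of pairs. We denote by
\[
\Phi_u\colon A^*\longrightarrow\unit(r)
\]
the morphism that corresponds to $\beta\circ(\id\otimes x_u)\colon A^*\otimes\unit(-r)\to\unit$.
\end{definition}

The underlying functor of $\Phi_u$ is $\beta(-,F)$, and its structure map is the composite
\begin{equation}\label{eq:structure map}
\beta(TP,F)\xrightarrow{\ u\ }\beta(TP,F\otimes\calE[-1])[r]\xrightarrow{\ \eqref{eq:beta}\ }\beta(P,F)[r] \ .
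\end{equation}

\begin{proposition}\label{prop:detection}
There are an integer $i\geq1$ and finitely many classes $\zeta_1,\ldots,\zeta_l\in\tK_i(A^*)$ with the following property. If $u\colon F\to F\otimes\calE[m]$ is a morphism in $\Perf(Y)$ and $\Phi_u$ sends all $\zeta_b$ to zero, then $\tr(u)$ maps to zero in $H^m(Y,\calE\otimes\DB_Y)$.
\end{proposition}

\begin{proof}
As $\HH(-/k)$ is symmetric monoidal and the diagram is finite,
\[
H=\colim_\alpha\,\HH(A_\alpha^\vee/k)\qquad\text{and}\qquad H^\vee=\lim_\alpha\,\HH(A_\alpha/k)
\]
are mutually dual perfect complexes of $k$-vector spaces. Choose a basis $z_1,\ldots,z_l$ of $\pi_rH$. By \eqref{eq:base change} there is a finitely generated subfield $k_0\subseteq k$ such that each $z_b$ lifts to a class $z_b'\in\pi_r\colim_\alpha\HH(A^\vee_\alpha/k_0)$. Let $e$ be the transcendence degree of $k_0$ and put $i=r+e$. The complex $\calE^\vee$ lives in non-positive degrees, so Lemma \ref{lem:lambda} and Proposition \ref{prop:Goodwillie} provide maps
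\[
\colim_\alpha\,\HH(A_\alpha^\vee/k_0)[e]\xrightarrow{\ \lambda\ }\colim_\alpha\,\tHN(A_\alpha^\vee)\xleftarrow{\ \sim\ }\colim_\alpha\,\tK(A_\alpha^\vee)_\Q\longrightarrow\tK(A^*)_\Q \ .
\]
Let $\zeta_b\in\tK_i(A^*)$ be a class that represents a non-zero integer multiple of the image of $z'_b$.

Suppose that $\Phi_u$ sends all $\zeta_b$ to zero. We apply the naturality of $\lambda$ and of the Chern character to the compatible morphisms $A_\alpha^\vee\to A^*\to\unit(r)$. It shows that the image of $z_b'$ in $\pi_r\HH(\unit(r)/k_0)$ is annihilated by $\lambda$. By Lemma \ref{lem:lambda}, this image is zero. Hence the map $\pi_rH\to\pi_r\HH(\unit(r)/k)=k$ induced by $\Phi_u$ is zero.

By the definition of $\beta$, the family of morphisms $A_\alpha^\vee\to\unit(r)$ is dual to the family $\unit(-r)\to A\to A_\alpha$. So the map $\pi_rH\to k$ is the pairing with the image of $\ch(u)$ in $\pi_{-r}H^\vee$, and this image must vanish. Finally, Lemma \ref{lem:rank part} and (DB2) give a map
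\[
\pi_{-r}H^\vee\longrightarrow\pi_{-r}\lim_\alpha R\Gamma\big(Y_\alpha,\calE_{Y_\alpha}[-1]\big)=H^m\big(Y,\calE\otimes\DB_Y\big)
\]
that sends the image of $\ch(u)$ to the image of $\pm\tr(u)$.
\end{proof}

\subsection{Vanishing of traces}

\begin{theorem}\label{thm:traces}
There is an object $G\in D^b(Y)$ with the following property. If $u\colon F\to F\otimes\calE[m]$ factors in $\Perf(Y)$ as
\[
F=F_0\longrightarrow F_1\longrightarrow\cdots\longrightarrow F_{m+1}\longrightarrow F\otimes\calE[m]
\]
and the first $m+1$ maps are $G$-coghost, then $\tr(u)$ maps to zero in $H^m(Y,\calE\otimes\DB_Y)$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:vanishing} to each of the classes $\zeta_b$ of Proposition \ref{prop:detection}, and let $Z\in\calC$ be the direct sum of the resulting objects. Then every $Z$-negligible morphism sends all $\zeta_b$ to zero.

The functor $h(F)=H^0(\beta(TZ,F))^\vee$ on $\Perf(Y)$ is contravariant and cohomological, and $\bigoplus_jh(F[j])$ is finite-dimensional for every $F$. On a projective scheme over a field, every such functor is represented by an object of the bounded derived category \cite[Theorem A.1]{BondalVanDenBergh}. Let $G\in D^b(Y)$ represent $h$. Then every $G$-coghost map between perfect complexes induces zero on $H^*(\beta(TZ,-))$.

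Now let $u$ be as in the statement. Put $W_a=\beta(T-,F_a)$ for $0\leq a\leq m$ and $W_r=\beta(-,F)[r]$. The structure map \eqref{eq:structure map} factors as $W_0\to\cdots\to W_m\to W_r$, where the last arrow passes through $\beta(T-,F_{m+1})$. Each of these $r$ arrows is zero on cohomology at $Z$. Thus $\Phi_u$ is $Z$-negligible, and we conclude by Proposition \ref{prop:detection}.
\end{proof}

\section{Generating the derived category}

We now return to the Rouquier dimension. We first treat coghost maps on arbitrary projective varieties, then varieties with Du Bois singularities, and finally local rings.

\subsection{Arbitrary singularities}

\begin{theorem}\label{thm:coghosts}
Let $X$ be a projective variety of dimension $n$. There is an object $G\in D^b(X)$ such that, whenever $f\colon F\to F'$ is a composite of $n+1$ $G$-coghost maps between perfect complexes, the morphism $(1\otimes\eta)\circ f\colon F\to F'\otimes\DB_X$ is zero.
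\end{theorem}

\begin{proof}
Let $\omega_X^\bullet$ be the dualizing complex of $X$ and put
\[
\calM=R\mathcal{H}om\big(\DB_X,\omega_X^\bullet\big)[-n]\in D^b(X) \ .
\]
At the generic point of an $n$-dimensional component, $X$ is smooth and $\calM$ is a line bundle in degree zero. So we can choose $\pi\colon Y\to X$ and $\gamma\colon\pi^*\calM\to\calE$ as in Proposition \ref{prop:Grassmannian}. Let $G_Y\in D^b(Y)$ be the object given by Theorem \ref{thm:traces} for $m=n$, and put $G=\pi_*G_Y$. By adjunction, $\pi^*$ takes $G$-coghost maps to $G_Y$-coghost maps.

By Grothendieck duality, the vector spaces $\Hom(F,F'\otimes\DB_X)$ and $\Hom(F',F\otimes\calM[n])$ are dual to each other. The pairing of $(1\otimes\eta)\circ f$ with a morphism $g\colon F'\to F\otimes\calM[n]$ is the image of $\tr(gf)$ under
\begin{equation}\label{eq:pairing}
H^n(X,\calM)\xrightarrow{\ \eta\ }H^n\big(X,\calM\otimes\DB_X\big)\longrightarrow H^0(X,\omega_X^\bullet)\longrightarrow k \ ,
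\end{equation}
where the second map is induced by evaluation. Theorem \ref{thm:traces} applies to
\[
u=(1\otimes\gamma)\circ\pi^*(gf)\colon\pi^*F\longrightarrow\pi^*F\otimes\calE[n] \ .
\]
It shows that $\tr(u)=\gamma(\pi^*\tr(gf))$ maps to zero in $H^n(Y,\calE\otimes\DB_Y)$. By the injectivity in Proposition \ref{prop:Grassmannian}, the first map in \eqref{eq:pairing} already annihilates $\tr(gf)$. As $g$ was arbitrary, we have $(1\otimes\eta)\circ f=0$.
\end{proof}

\subsection{Du Bois singularities}
To pass from coghost maps to generation, we adapt the converse coghost lemma of \cite{OppermannStovicek}. Some care is needed, because we do not assume that a Du Bois variety has a Du Bois compactification.

For a variety $X$ and $G\in D^b(X)$, a \emph{$G$-sum} is an object $\bigoplus_{j\geq j_0}G[j]^{\oplus a_j}$ with $j_0\in\Z$ and $a_j\in\Z_{\geq0}$. Only finitely many summands contribute to each cohomological degree. So a $G$-sum lies in $D^-_{\mathrm{coh}}(X)$ and agrees with the corresponding product. The following lemma is a variant of an argument in \cite[Section 2.2]{BondalVanDenBergh}.

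\begin{lemma}\label{lem:finite sums}
Suppose that $C$ has a filtration with $l$ graded pieces, all of which are $G$-sums. Then every morphism from $C$ to an object $M\in D^b(X)$ factors through an object of $\langle G\rangle_l$.
\end{lemma}

\begin{proof}
For $l=1$ we note that $\Hom(\bigoplus_{j\geq j_1}G[j]^{\oplus a_j},M)=0$ for $j_1\gg0$. For $l>1$, choose a triangle $C'\to C\to C''$ in which $C'$ is a $G$-sum and $C''$ has $l-1$ graded pieces. The map $C'\to M$ factors through some $L'\in\langle G\rangle_1$. Let $M''$ be the cone of $L'\to M$. Then $C\to M''$ factors through $C''$, and hence, by induction, through some $L''\in\langle G\rangle_{l-1}$. So $C\to M$ factors through the homotopy fiber product $M\times_{M''}L''$, which is an extension of $L''$ by $L'$.
\end{proof}

\begin{theorem}\label{thm:dimension}
Let $X$ be a quasi-projective variety with Du Bois singularities. Then $\Rdim D^b(X)=\dim X$.
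\end{theorem}

\begin{proof}
Put $n=\dim X$. The inequality $\Rdim D^b(X)\geq n$ holds for all varieties by \cite[Section 7]{Rouquier}. Choose a projective variety $\overline X$ that contains $X$ as a dense open subset, and let $G\in D^b(\overline X)$ be as in Theorem \ref{thm:coghosts}. Since $\eta$ is an isomorphism over $X$, every composite of $n+1$ $G$-coghost maps between perfect complexes on $\overline X$ restricts to zero on $X$. Every object of $D^b(X)$ extends to $D^b(\overline X)$, so it suffices to show that $M|_X\in\langle G|_X\rangle_{n+1}$ for all $M\in D^b(\overline X)$.

Starting from $M_0=M$, we define objects $M_a\in D^-_{\mathrm{coh}}(\overline X)$ inductively. The spaces $\Hom(M_a,G[j])$ are finite-dimensional and vanish for $j\ll0$. Let $M_{a+1}$ be the fiber of the canonical map
\[
M_a\longrightarrow\prod_j\Hom(M_a,G[j])^\vee\otimes_kG[j] \ ,
\]
whose target is a $G$-sum. Then $M_{a+1}\to M_a$ is $G$-coghost, and the cone $C$ of $M_{n+1}\to M$ has a filtration whose $n+1$ graded pieces are $G$-sums.

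We claim that $M_{n+1}\to M$ restricts to zero on $X$. Represent each $M_a$ by a bounded above complex of vector bundles. Its brutal truncations $F_a=M_a^{\geq -t_a}$ are perfect, and the cone of $F_a\to M_a$ lives in degrees $<-t_a$. We choose the integers $t_a$ by descending induction. First take $t_{n+1}$ so large that
\begin{equation}\label{eq:approximation}
\Hom\big(M_{n+1}|_X,M|_X\big)\longrightarrow\Hom\big(F_{n+1}|_X,M|_X\big)
\end{equation}
is injective. Suppose that $F_{a+1}$ has been chosen. As it is perfect, the composite $F_{a+1}\to M_{a+1}\to M_a$ lifts to $F_a$ for $t_a\gg0$. Moreover, $\Hom(F_{a+1},G[j])$ is non-zero for only finitely many $j$. For these $j$ and for $t_a\gg0$, every map $F_a\to G[j]$ extends to $M_a$. The lift $F_{a+1}\to F_a$ is then $G$-coghost, because $M_{a+1}\to M_a$ is.

We have thus factored $F_{n+1}\to M$ through a composite $F_{n+1}\to F_0$ of $n+1$ $G$-coghost maps between perfect complexes. This composite vanishes on $X$, and the claim follows from the injectivity of \eqref{eq:approximation}. Consequently, $M|_X$ is a direct summand of $C|_X$. By Lemma \ref{lem:finite sums}, the retraction $C|_X\to M|_X$ factors through an object of $\langle G|_X\rangle_{n+1}$, of which $M|_X$ is then a direct summand.
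\end{proof}

\subsection{Local rings}

\begin{corollary}\label{cor:local}
Let $R$ be the local ring of a variety over $k$ at a point, not necessarily closed, at which the variety has Du Bois singularities. Then the bounded derived category of finitely generated $R$-modules has Rouquier dimension $\dim R$.
\end{corollary}

\begin{proof}
The lower bound holds for all commutative Noetherian rings by \cite{Mifune}. Write $R=S_{\mathfrak p}$ for a reduced finitely generated $k$-algebra $S$ with Du Bois singularities. Choose $t_1,\ldots,t_c\in S$ that map to a transcendence basis of the residue field of $R$ over $k$. Then $R$ is the local ring of a closed point of the generic fiber $X$ of $(t_1,\ldots,t_c)\colon\Spec S\to\mathbb A^c_k$. This is an affine variety over $k(t_1,\ldots,t_c)$. It has Du Bois singularities, since the formation of $\DB$ commutes with passing to the generic fiber. After shrinking $X$ we may assume that $\dim X=\dim R$. Localization from $D^b(X)$ to $R$ is essentially surjective, so the upper bound follows from Theorem \ref{thm:dimension}.
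\end{proof}

\end{document}
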